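\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\supp}{supp}

\title{A Simple Ascending-Price Algorithm for\\ Generalized Flow Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Olver and V\'egh that a maximum generalized flow can be found in strongly polynomial time, using $O(mn(m+n\log n)\log(n^2/m))$ arithmetic operations. The proof yields the better bound $O(n^2(m+n\log n))$. Our algorithm alternates between raising node prices and sending one unit of value along a path. In the analysis, the sink is treated as an ordinary node whose demand is the unknown optimum value. It then suffices to bound excesses from above, since duality supplies the lower bounds.
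\end{abstract}

\section{Introduction}
In a generalized flow network, every arc $e$ has a gain factor $\gamma_e>0$, and each unit that enters the arc arrives as $\gamma_e$ units. The maximization problem asks for a flow that meets given node demands and delivers as much as possible to a sink. Gains describe, for example, leakage or the exchange of one commodity for another; see \cite[Chapter~15]{amo}.

Goldberg, Plotkin, and Tardos~\cite{gpt} showed how to solve the problem combinatorially in polynomial time. Strong polynomiality was established much later by V\'egh~\cite{vegh}, whose algorithm needs $O(n^3m^2)$ operations on an uncapacitated network with $n$ nodes and $m$ arcs. Olver and V\'egh~\cite{ov} found a considerably simpler algorithm and reduced the bound to $O(mn(m+n\log n)\log(n^2/m))$. We know of no later simplification or improvement of their result.

Our starting point is the central idea of \cite{ov}: measure the flow in units set by the dual solution, keep it integral in these units, and allow it to be infeasible. In \cite{ov} this idea needs a good deal of support. A first phase finds a feasible flow, which is then rounded. The dual solution is shown to stay \emph{safe}, meaning that its tight arcs always carry some feasible flow. Arcs are contracted, and flow decompositions justify pulling solutions back through the recursion. A token scheme accounts for the progress lost in contractions, and a further subroutine rounds the dual solution to keep its encoding short.

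Our proof needs none of these steps. Correctness follows from comparing the current dual solution with a fixed optimal one (Lemma~\ref{lem:compare}). The running time follows from one inequality on trees (Lemma~\ref{lem:tree}), which gives $O(n^2)$ augmentations in place of $O(mn\log(n^2/m))$. The only results used without proof are linear programming duality and textbook algorithms for shortest paths and ordinary maximum flows. Section~\ref{sec:overview} identifies the ideas we take from earlier work.

\paragraph{The context of strongly polynomial linear programming.}
Dadush, Koh, Natura, Olver, and V\'egh~\cite{dknov} solved the minimum cost generalized flow problem in strongly polynomial time by an interior point method. Recent preprints \cite{openai,ltf} give strongly polynomial algorithms for arbitrary linear programs; the faster one has exponent $50$ in the number of constraints. These results are far more general, but their proofs are much longer and they do not give the running time of \cite{ov}.

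\medskip
Section~\ref{sec:prelim} states the problem and the theorem. Sections~\ref{sec:alg} and~\ref{sec:analysis} describe and analyze the algorithm under an assumption on the network, which Section~\ref{sec:general} removes. Section~\ref{sec:conclusion} poses two questions.

\section{Problem and preliminaries}\label{sec:prelim}
An instance $\cI=(V,E,t,\gamma,b)$ consists of a directed graph with $n$ nodes and $m$ arcs, a sink $t\in V$, gains $\gamma_e>0$, and demands $b_i\in\R$ for $i\ne t$. As in \cite{ov}, the input graph is simple and weakly connected, so $m\ge n-1$. The auxiliary graphs that we build may have parallel arcs. We write $\delta^-(U)$ and $\delta^+(U)$ for the arcs entering and leaving a node set $U$, and put
\[
\nabla f_i:=\sum_{e\in\delta^-(i)}\gamma_ef_e-\sum_{e\in\delta^+(i)}f_e .
\]
The problem and its dual (with the sign of the dual objective reversed) are
\begin{align}
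&\max\bigl\{\nabla f_t:\ \nabla f_i\ge b_i\ \ \forall i\ne t,\ \ f\ge0\bigr\},\tag{P}\label{primal}\\
&\max\Bigl\{\sum_{i\ne t}b_iy_i:\ \gamma_{ij}y_j\le y_i\ \ \forall ij\in E,\ \ y_t=1,\ \ y\ge0\Bigr\}.\tag{D}\label{dual}
\end{align}
The form of the dual used in \cite{ov} is obtained by substituting $y_i=\mu_t/\mu_i$, where $\mu_i=\infty$ stands for $y_i=0$.

\begin{theorem}\label{thm:main}
A deterministic strongly polynomial algorithm determines, for every instance, whether \eqref{primal} is infeasible, is unbounded, or has an optimum. In the last case it outputs optimal solutions of \eqref{primal} and \eqref{dual}. It uses $O(n^2(m+n\log n))$ arithmetic operations and comparisons.
\end{theorem}

Strong polynomiality includes the requirement that, on rational input, all numbers computed have encoding length polynomial in that of the input. Since $m\log(n^2/m)=\Omega(n)$ for $n-1\le m\le n(n-1)$, Theorem~\ref{thm:main} implies \cite[Theorem~2.1]{ov}.

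\paragraph{Prices and optimality.}
We think of $y_i$ as the price of the commodity at node $i$. A vector $y\ge0$ is \emph{valid} if $\gamma_{ij}y_j\le y_i$ for every arc $ij$; we do not require $y_t=1$. An arc is \emph{tight} if equality holds. For valid $y$ and any $f\ge0$,
\begin{equation}\label{eq:weak}
\sum_{i\in V}y_i\nabla f_i=\sum_{ij\in E}f_{ij}(\gamma_{ij}y_j-y_i)\le0,
\end{equation}
with equality if $f$ uses only tight arcs. By linear programming duality, \eqref{primal} has an optimum if and only if \eqref{dual} does. Feasible solutions $f$ and $y$ are both optimal if and only if $f$ uses only tight arcs and $\nabla f_i=b_i$ for every $i\ne t$ with $y_i>0$.

\paragraph{Standard subroutines.}
The gain $\gamma(P)$ of a path or cycle $P$ is the product of the gains of its arcs. A directed cycle is \emph{flow generating} if its gain exceeds $1$. We run shortest path algorithms with products in place of sums. In $O(nm)$ operations, the Bellman--Ford algorithm finds a flow generating cycle or, if there is none, the highest gain of a path from each node to $t$ \cite[Chapter~5]{amo}. For lengths at least $1$, Dijkstra's algorithm finds paths of minimum product from a source in $O(m+n\log n)$ operations~\cite{ft}. An ordinary maximum flow can be found with $O(n^2m)$ additions, subtractions and comparisons~\cite{dinitz}.

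\paragraph{A standing assumption.}
Until Section~\ref{sec:general} we assume the following.
\begin{itemize}
\item[$(\star)$] There is no flow generating cycle, and for a given number $M\ge1$, every node $i\ne t$ has arcs $ti$ and $it$ of gain $1/M$.
\end{itemize}
It is then enough to solve the dual.

\begin{lemma}\label{lem:primal}
Under $(\star)$, all feasible solutions of \eqref{dual} lie in $[1/M,M]^V$, and an optimal one exists. Given an optimal $y$, one maximum flow computation finds $f\ge0$ that uses only tight arcs and has $\nabla f_i=b_i$ for all $i\neq t$.
\end{lemma}
\begin{proof}
The arcs $it$ and $ti$ give the bounds on $y_i$. The highest gains of paths to $t$ form a feasible solution, so an optimum exists by compactness. As $y>0$, duality shows that the required $f$ exists. On tight arcs, the substitution $x_{ij}=y_if_{ij}$ turns its equations into $x(\delta^-(i))-x(\delta^+(i))=b_iy_i$ for $i\ne t$. This is an ordinary feasible flow problem, in which $t$ has demand $-\sum_{i\ne t}b_iy_i$.
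\end{proof}

\section{The generalized flow algorithm}\label{sec:alg}
\subsection{Technical overview}\label{sec:overview}
On a tight arc, the value $x_{ij}=y_if_{ij}$ of a flow is the same at both ends. We therefore store an ordinary integral flow $x$ of value, and hold it fixed while prices rise. Higher prices make supplies worth more, which releases further units to send. We send a unit to meet a demand if one is outstanding, and otherwise to the sink. Once an arc carries $2n$ units, its ends are merged and the ratio of their prices is fixed for good.

The integral flow, its forest support, and the use of anchors to bound encoding lengths come from \cite{ov}. Measuring progress by the values of the demands follows \cite{vegh,ov}. Both papers fix arcs of large flow, a technique that goes back to Tardos~\cite{tardos} and Orlin~\cite{orlin93}. Price increases alternate with augmentations of money also in Orlin's algorithm for Fisher markets~\cite{orlin10}. Comparing two dual solutions through level sets, as we do in Lemma~\ref{lem:compare}, is a standard device in network optimization.

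We depart from \cite{ov} in three ways.
\begin{itemize}
\item We never require the tight arcs to carry a feasible flow. Instead we bound the excess of the sink relative to the optimum value. The algorithm does not know this value, but it maintains the bound by raising the sink's price, or sending it a unit, only when all other demands are met.
\item Every update raises all prices as far as they can go. This alone keeps their encodings short.
\item We charge the growth of large demands to the simultaneous growth of small ones in the same tree of the flow. Each merged set can then be given a fresh budget of $O(n)$, and nothing needs to be tracked across merges.
\end{itemize}

\subsection{States and blocks}
\begin{definition}
A \emph{state} is a pair $(x,y)$, where $y>0$ is valid, $x\in\{0,1,\dots,2n\}^E$, and the arcs of $\supp(x)=\{e:x_e>0\}$ are tight and form a forest when directions are ignored. An arc $e$ is \emph{abundant} if $x_e=2n$.
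\end{definition}
The components of $(V,\supp(x))$ are called \emph{trees}, and the components formed by the abundant arcs are called \emph{blocks}. Both may be single nodes. We denote the block containing $t$ by $T$. For $U\subseteq V$, define the net inflow, the value of the demand, and the \emph{excess} by
\[
z(U):=x(\delta^-(U))-x(\delta^+(U)),\qquad
\beta(U):=\sum_{i\in U}b_iy_i,\qquad
\ex(U):=z(U)-\beta(U).
\]
All three are additive over disjoint sets. The algorithm evaluates them only for blocks other than $T$; a number $b_t$ will be chosen in the analysis.

A block $K\ne T$ is a \emph{supplier} if $\beta(K)<0$, and a \emph{consumer} if $\beta(K)>0$. Any block $K\ne T$ with $\ex(K)\le0$ is called \emph{short}. A supplier with $\ex(K)=2|K|$ is called \emph{full}. Scaling up the prices of a block increases its excess if it is a supplier and decreases it if it is a consumer.

\subsection{Raising prices and sending flow}
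The \emph{residual graph} has every arc $ij\in E$, with length $\ell_{ij}:=y_i/(\gamma_{ij}y_j)\ge1$, and the reverse of every arc of $\supp(x)$, with length $1$. A residual path is \emph{tight} if all its lengths are $1$.

The subroutine \textsc{Raise}$(\cA)$ takes a nonempty family $\cA$ of blocks. Each $K\in\cA$ has a \emph{cap}
\[
u_K:=\begin{cases}
(z(K)-2|K|)/\beta(K)&\text{if $K$ is a supplier},\\
z(K)/\beta(K)&\text{if $K$ is a consumer},\\
1&\text{if $K=T$}.
\end{cases}
\]
Multiplying the prices in $K$ by $u_K$ would make a supplier full, and would bring the excess of a consumer to $0$. With one run of Dijkstra's algorithm, starting from the label $u_K$ on the nodes of each $K\in\cA$, the subroutine computes
\[
\lambda_j:=\min\Bigl\{u_K\prod_{e\in P}\ell_e:\ K\in\cA,\ P\text{ is a residual path from a node of $K$ to $j$}\Bigr\}.
\]
It then replaces $y_j$ by $\lambda_jy_j$ for all $j\in V$. A block $K\in\cA$ is an \emph{anchor} if $\lambda=u_K$ on $K$.

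\begin{lemma}\label{lem:raise}
Suppose \textsc{Raise}$(\cA)$ is applied to a state and all caps are at least $1$. Then $1\le\lambda<\infty$, $\lambda$ is constant on every tree, and $\lambda\le u_K$ on every $K\in\cA$. The result is a state in which every node is reached by a tight path from an anchor.
\end{lemma}
\begin{proof}
The bounds follow from the definition, as the graph is strongly connected by $(\star)$. Every residual arc $ij$ satisfies $\lambda_j\le\lambda_i\ell_{ij}$. For $ij\in E$, this says that the new prices are valid. An arc of $\supp(x)$ has length $1$ in both directions, so its ends get the same factor and it stays tight. Finally, let $K$ and $P$ attain the minimum for $j$. Then every initial segment of $P$ attains the minimum for its last node. Hence $\lambda=u_K$ at the first node of $P$, and so on all of $K$; and $\lambda_v=\lambda_i\ell_{iv}$ for every arc $iv$ of $P$, so $P$ becomes tight.
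\end{proof}

The subroutine \textsc{Send}$(Q)$, also called an \emph{augmentation}, is applied after \textsc{Raise} to a block $Q$ that is not an anchor. It takes a tight path $P$ from an anchor $K$ to $Q$ and reroutes it as follows. From the first node, go along $\supp(x)$ to the last node of $P$ in the same tree, take the next arc of $P$, and repeat. The new path is tight, visits each tree at most once, and uses only arcs of $\supp(x)$ within trees. Along this path, increase $x$ by $1$ on forward arcs and decrease it by $1$ on backward arcs, \emph{leaving abundant arcs unchanged}.

The result is a state, because the arcs added to the support link distinct trees in a path. Abundant arcs lie within blocks, so skipping them does not affect the net inflow of any block. Thus $z(K)$ decreases by $1$, $z(Q)$ increases by $1$, and all other blocks keep their net inflow. Some arcs may become abundant; we update the blocks in a separate step.

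\subsection{The overall algorithm}
Algorithm~\ref{alg:main} combines the two subroutines. Here $\|b\|_1=\sum_{i\ne t}|b_i|$.

\begin{algorithm}[ht]
\caption{\textsc{Ascending-Prices}}\label{alg:main}
\begin{algorithmic}[1]
\Require An instance satisfying $(\star)$.
\Ensure An optimal solution of \eqref{dual}.
\State $x\gets0$; \ $\alpha\gets1/(M(1+\|b\|_1))$.
\State $y_i\gets\alpha\cdot\max\{\gamma(P):P\text{ is a path from $i$ to $t$}\}$ for all $i\in V$.
\While{there is a supplier or a consumer}
  \State \textsc{Raise}(all suppliers and $T$).\label{l:raise1}
  \If{some block $Q$ is short}
    \State \textsc{Send}$(Q)$.\label{l:send1}
  \Else
    \State \textsc{Raise}(all suppliers and all consumers).\label{l:raise2}
    \State \textbf{if} no block is short \textbf{then} \textsc{Send}$(T)$.\label{l:send2}
  \EndIf
  \State Merge the blocks joined by new abundant arcs.\label{l:merge}
\EndWhile
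\State \Return $y/y_t$.
\end{algorithmic}
\end{algorithm}

\section{Analysis}\label{sec:analysis}
\begin{theorem}\label{thm:core}
Under $(\star)$, Algorithm~\ref{alg:main} returns an optimal solution of \eqref{dual} after $O(n^2)$ iterations. It is strongly polynomial and uses $O(n^2(m+n\log n))$ operations.
\end{theorem}

For the analysis, fix an optimal solution $y^*$ of \eqref{dual} and give the sink the demand
\[
b_t:=-\sum_{i\ne t}b_iy^*_i,
\]
which is the optimum value of \eqref{primal}. Now $\beta(U)$ and $\ex(U)$ are defined for every $U\subseteq V$. For every valid $w>0$, the vector $w/w_t$ is feasible for \eqref{dual}. Therefore
\begin{equation}\label{eq:opt}
\sum_{i\in V}b_iw_i\le0,\quad\text{with equality if and only if $w/w_t$ is optimal.}
\end{equation}

\subsection{Correctness}
Let $r_i:=y^*_i/y_i>0$. We will maintain two invariants.
\begin{itemize}
\item[(A)] $\ex(K)\le2|K|$ for every block $K$, including $T$.
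\item[(B)] On every block $K$, the ratio $r$ has a constant value $r_K$.
\end{itemize}
The next lemma uses only that the blocks partition $V$, so it also applies between an augmentation and the following merge.

\begin{lemma}\label{lem:compare}
The following hold in every state.
\begin{enumerate}
\item[(i)] Under (A), $|\ex(U)|\le2n$ for every union $U$ of blocks.
\item[(ii)] Under (B), if $\ex(K)\ge0$ for all blocks $K\ne T$, then $\ex(T)\le0$.
\item[(iii)] Under (A) and (B), every abundant arc $pq$ has $r_p=r_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By (A), $\ex(U)\le2n$. By \eqref{eq:opt}, $\ex(V)=-\beta(V)\ge0$, so $\ex(U)\ge-\ex(V\setminus U)\ge-2n$.

(ii) An arc $ij\in\supp(x)$ has $\gamma_{ij}y_j=y_i$ and $\gamma_{ij}y^*_j\le y^*_i$. Hence
\begin{equation}\label{eq:mono}
r_j\le r_i\qquad\text{for all }ij\in\supp(x).
\end{equation}
The claim follows from
\[
\sum_Kr_K\ex(K)=\sum_{ij\in E}x_{ij}(r_j-r_i)-\sum_{i\in V}b_iy^*_i\le0 .
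\]

(iii) Suppose not, so that $r_p>r_q$ by \eqref{eq:mono}. The set $U:=\{i:r_i\le r_q\}$ is a union of blocks by (B). The arc $pq$ enters $U$, and by \eqref{eq:mono} no arc of $\supp(x)$ leaves it. Thus $z(U)\ge2n>2|U|\ge\ex(U)$, that is, $\beta(U)>0$.

Obtain $w$ from $y^*$ by adding $\varepsilon y_i$ at each $i\in U$, where $\varepsilon>0$. Since $y$ and $y^*$ are valid, only an arc $ij$ entering $U$ can violate the validity of $w$. Such an arc has $r_j<r_i$, so
$\gamma_{ij}y^*_j=r_j\gamma_{ij}y_j<r_iy_i=y^*_i$.
Hence $w$ is valid for small $\varepsilon$. But $\sum_{i\in V}b_iw_i=\varepsilon\beta(U)>0$, contradicting \eqref{eq:opt}.
\end{proof}

\begin{lemma}\label{lem:invariants}
In Algorithm~\ref{alg:main}, all caps are at least $1$, and every augmentation starts at $T$ or at a full supplier and ends at a block that is not an anchor. After initialization and after every later step, $(x,y)$ is a state satisfying (A) and (B). If the algorithm stops, its output is optimal.
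\end{lemma}
\begin{proof}
Initially the blocks are single nodes, so (B) holds. By Lemma~\ref{lem:primal}, $y_i\le M\alpha$ for all $i$ and $|b_t|\le M\|b\|_1$; also $y_t=\alpha$. Hence $|b_i|y_i\le1$ for all $i\in V$, which gives (A). We now check the steps in turn. By Lemma~\ref{lem:raise}, \textsc{Raise} with caps at least $1$ preserves (B), and \textsc{Send} does not change prices.

\emph{Line~\ref{l:raise1}.} The caps are at least $1$ by (A), and they preserve (A) for suppliers. Prices in $T$ do not change, and the excess of any other block does not increase.

\emph{Line~\ref{l:send1}.} Each anchor is $T$ or a full supplier, so the short block $Q$ is not an anchor. Only the excess of $Q$ increases, and it becomes at most $1$.

\emph{Line~\ref{l:raise2}.} The caps are at least $1$, by (A) and because no block is short. They ensure that $0\le\ex(K)\le2|K|$ still holds for all $K\ne T$. Lemma~\ref{lem:compare}(ii), applied to the new state, gives $\ex(T)\le0$.

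\emph{Line~\ref{l:send2}.} A consumer that is an anchor is short. So if a unit is sent, all anchors are full suppliers, and afterwards $\ex(T)\le1$.

\emph{Line~\ref{l:merge}.} Merging preserves (B) by Lemma~\ref{lem:compare}(iii), and (A) because both of its sides are additive.

At termination, $\beta(K)=0$ for all $K\ne T$. Then $0=\sum_{i\in V}b_iy^*_i=\sum_Kr_K\beta(K)=r_T\beta(T)$. Hence $\beta(V)=0$, and $y/y_t$ is optimal by \eqref{eq:opt}.
\end{proof}

\subsection{Bounding the number of augmentations}
Call a block $K$ (possibly $T$) \emph{heavy} if $|z(K)|\ge14n$, and \emph{light} otherwise. \textsc{Raise} does not change this classification. By Lemma~\ref{lem:compare}(i), heavy blocks have $|\beta(K)|\ge12n$ and light blocks have $|\beta(K)|\le16n$.

\begin{lemma}\label{lem:tree}
Consider a tree at the start of a call to \textsc{Raise}. Let $H$ and $L$ be the sums of $|\beta(K)|$ over its heavy blocks and its light blocks, respectively. Then $H\le2L$.
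\end{lemma}
\begin{proof}
Suppose the tree has $h\ge1$ heavy blocks, so $H\ge12nh$. Blocks are subtrees, so we may view it as a tree on its blocks. Root it at a heavy block, and delete the arc joining each other heavy block to its parent. This leaves pieces $U_1,\dots,U_h$, each with exactly one heavy block. Every deleted arc carries at most $2n$ units and meets two pieces, so $\sum_k|z(U_k)|\le4nh$. Lemma~\ref{lem:compare}(i) then gives $\sum_k|\beta(U_k)|\le6nh$. The value of $\beta$ on the heavy block of $U_k$ is $\beta(U_k)$ minus its values on the light blocks of $U_k$. Therefore $H\le6nh+L\le H/2+L$.
\end{proof}

\begin{lemma}\label{lem:count}
Algorithm~\ref{alg:main} performs $O(n^2)$ augmentations and $O(n^2)$ iterations.
\end{lemma}
\begin{proof}
Consider any finite initial part of the execution. Blocks change only by merging, so fewer than $2n$ different sets occur as blocks. While $K$ is a block, $\beta(K)$ is only ever multiplied by factors at least $1$. Let $g_K$ be the total growth of $|\beta(K)|$ during this time.

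If \textsc{Raise} scales a tree by $\lambda$, then its heavy blocks grow by $(\lambda-1)H$ in total and its light blocks by $(\lambda-1)L$. By Lemma~\ref{lem:tree}, light blocks account for at least a third of all growth. A block grows by at most $16n$ over all the calls in which it is light, since $|\beta(K)|$ never decreases and is at most $16n$ after each of them. Hence
\[
\sum_Kg_K\le3\cdot2n\cdot16n=96n^2 .
\]

Now fix a block $K$ with $t\notin K$. It receives a unit only when it is short, and sends one only when it is a full supplier. Sending leaves it with excess at least $1$, and \textsc{Raise} does not decrease the excess of a supplier. So after sending once, $K$ never receives again. Thus $z(K)$ first rises and then falls, by $1$ for each augmentation that ends or starts at $K$. By Lemma~\ref{lem:compare}(i), $z(K)=\beta(K)+\ex(K)$ stays in an interval of length $g_K+4n$. So there are at most $2(g_K+4n)$ such augmentations. Every augmentation has an end other than $T$, and the total is at most $\sum_K2(g_K+4n)\le208n^2$.

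Finally, if an iteration has no augmentation, then line~\ref{l:raise2} made some block short. Its excess decreased, so it is a consumer. It is still short after the next execution of line~\ref{l:raise1}, and the next iteration augments.
\end{proof}

\subsection{Bounding the work per augmentation}
Initialization takes $O(nm)$ operations. An iteration consists of at most two runs of Dijkstra's algorithm and $O(m+n)$ further operations. It remains to bound encoding lengths.

Let the input be rational, of encoding length $N$. If two nodes are connected by tight arcs, ignoring directions, then the ratio of their prices is a product of gains and inverse gains along a simple path. It therefore has encoding length $O(N)$. After a call to \textsc{Raise}, every node $j$ is connected in this way to all nodes of some anchor $K$. If $K\ne T$, then $\beta(K)$ equals $z(K)$ or $z(K)-2|K|$, and so is a nonzero integer of absolute value at most $2n^2$. Hence
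\[
y_j=\frac{\beta(K)}{\sum_{i\in K}b_i\,(y_i/y_j)}
\]
has encoding length $O(nN)$. The price $y_t$ starts at $\alpha$ and changes only in line~\ref{l:raise2}, where $T$ is not an anchor, so it always obeys this bound. The bound then also holds for $y_j=y_t\,(y_j/y_t)$ when $K=T$.

All other numbers in an iteration are values of $x$, $z$, $\beta$ or $\ex$, caps, lengths, or products of a cap with at most $n$ lengths. These have polynomial encoding length as well. Together with Lemmas~\ref{lem:invariants} and~\ref{lem:count}, this proves Theorem~\ref{thm:core}.

\section{Removing the assumption}\label{sec:general}
We now derive Theorem~\ref{thm:main}, using a single run of Algorithm~\ref{alg:main}. The first step is the familiar big-$M$ construction. The second treats flow generating cycles in the same way as \cite[Section~5]{ov}.

\paragraph{Instances without flow generating cycles.}
Let $M:=2\prod_{e\in E}\max\{\gamma_e,1/\gamma_e\}$. For every $i\ne t$, add artificial arcs $ti$ and $it$ of gain $1/M$. A simple cycle through an artificial arc has gain less than $1$, so $(\star)$ holds. Theorem~\ref{thm:core} and Lemma~\ref{lem:primal} give valid prices $y>0$ with $y_t=1$, and a flow on tight arcs that meets every demand exactly. Let $f$ be its restriction to the original arcs. From now on all notation refers to the original instance. Artificial arcs that carried flow were tight, so for $i\ne t$,
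\begin{equation}\label{eq:art}
\nabla f_i<b_i\ \Longrightarrow\ y_i=M,
\qquad\qquad
\nabla f_i>b_i\ \Longrightarrow\ y_i=1/M .
\end{equation}

If $f$ is feasible, let $s:=t$. Otherwise choose $s\ne t$ with $\nabla f_s<b_s$. Let $S$ be the set of nodes that can reach $s$ using arcs of $E$ and reversed arcs of $\supp(f)$. Multiplying the price inequalities along a simple path to $s$ gives
\[
y_i\ge 2y_s/M>y_s/M\qquad\text{for all }i\in S.
\]
Let $y'$ agree with $y$ on $S$ and be zero elsewhere. No arc enters $S$, and no arc of $\supp(f)$ leaves it. Hence $y'$ is valid, and $f$ uses only arcs that are tight for $y'$.

If $s=t$, then $y'$ is feasible for \eqref{dual}. As $y_i>1/M$ on $S$, \eqref{eq:art} gives $\nabla f_i=b_i$ on $S\setminus\{t\}$. So $f$ and $y'$ are optimal.

If $s\ne t$, then $y_s=M$, so $y_i>1$ on $S$. Thus $t\notin S$, and \eqref{eq:art} gives $\nabla f_i\le b_i$ on $S$, with strict inequality at $s$. Hence $\sum_{i\in S}b_iy'_i>\sum_{i\in V}y'_i\nabla f_i=0$. A feasible flow $\hat f$ would give $\sum_{i\in S}b_iy'_i\le\sum_{i\in V}y'_i\nabla\hat f_i\le0$ by \eqref{eq:weak}. So \eqref{primal} is infeasible.

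\paragraph{Arbitrary instances.}
While there is a flow generating cycle, find one and delete all nodes reachable from it. Let $X$ be the set of deleted nodes; no arc of $E$ leaves $X$. For each $i\in X$ we have found a flow generating cycle and a path from it to $i$. Sending flow around the cycle and forwarding the surplus along the path gives, after scaling, a flow $h^i\ge0$ inside $X$ with net flow $1$ at $i$ and $0$ elsewhere.

Let $\cI'$ have node set $(V\setminus X)\cup\{t\}$ and the arcs with both ends outside $X$, and solve it as above. Every feasible flow of $\cI$ restricts to a feasible flow of $\cI'$, since no arc leaves $X$. So if $\cI'$ is infeasible, then so is $\cI$. Otherwise, let $f'$ and $y'$ be the optimal solutions found for $\cI'$. Then
\[
f:=f'+\sum_{i\in X\setminus\{t\}}\max\{b_i,0\}\,h^i
\]
is feasible for $\cI$. If $t\in X$, adding multiples of $h^t$ shows that \eqref{primal} is unbounded. If $t\notin X$, extend $y'$ by zero on $X$. This vector is feasible for \eqref{dual} and satisfies the optimality conditions together with $f$.

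\paragraph{Running time and encoding length.}
Finding $X$ takes at most $n$ Bellman--Ford computations. These, the flows $h^i$, and the maximum flow of Lemma~\ref{lem:primal} cost $O(n^2m)$ operations. Algorithm~\ref{alg:main} runs on at most $n$ nodes and $m+2(n-1)\le3m$ arcs, so the total is $O(n^2(m+n\log n))$.

The number $M$ and the Bellman--Ford labels are formed from products of polynomially many gains and inverse gains. Each entry of $h^i$ is obtained from a constant number of such products. The numbers in the maximum flow computation are integer combinations of the values $b_iy_i$, of absolute value $O(\sum_{i\ne t}|b_i|y_i)$. All of these have polynomial encoding length, and hence so does the output. This proves Theorem~\ref{thm:main}.

\section{Conclusions and future research}\label{sec:conclusion}
Orlin~\cite{orlin93} solves the uncapacitated minimum cost flow problem with $O(n\log n)$ shortest path computations. We use $O(n^2)$, because a block may send or receive on the order of $n$ single units before it is merged. Can larger augmentations close this gap?

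Our proof relies on artificial arcs of very small gain, a device that \cite{ov} deliberately avoids. They are harmless in exact arithmetic but undesirable in floating point. Is there an equally short analysis without them?

\end{document}
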